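# The generic form of Grad's conjecture for stable or extendable equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic smooth torus in ℝ³ is not a sheared flux surface of any smooth magnetohydrostatic equilibrium defined on both sides of it. Nor does it bound a smooth sheared equilibrium that is stable to short wavelengths near the edge. In particular, a generic toroidal domain carries no smooth force-free field with nested flux surfaces and nonzero edge shear. One residual set of tori works for all pressure and rotational transform profiles.

## 1. The problem and the result

A magnetohydrostatic equilibrium is a solution of

$$(\operatorname{curl}B)\times B=\nabla p,\qquad \operatorname{div}B=0.\tag{1.1}$$

Equivalently, $B$ is a steady Euler flow with Bernoulli function $-p$. Grad [1] found it "very unlikely that there exist a general class of toroidal equilibria with smooth $p$".

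### Previous results

The formulation of Grad's conjecture as a symmetry theorem [2] was disproved in 2026 by Gómez-Serrano, Liehr and Taylor [3]. Landreman [4] gave explicit counterexamples, including sheared ones. There are now examples with trivial symmetry group [5], examples of every knot type [6], and sheared force-free examples [7]. In these constructions the boundary is an output.

Burby, Cho and Ruth [8] point out that a weaker conjecture still stands: smooth solutions "fail to exist for generic plasma boundary shape and profile functions". This is the version that concerns the fixed-boundary problem of stellarator theory.

The closest rigorous obstructions that I know are due to Enciso and Peralta-Salas. In an axisymmetric toroidal domain, a locally generic divergence-free field is not topologically equivalent to an equilibrium [9]. A generic function is not the proportionality factor of a Beltrami field [10]. Neither result excludes equilibria with nested flux surfaces from any domain.

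### What is new

Smooth means $C^\infty$. Let $\mathcal T$ be the space of smooth embedded tori in $\mathbb R^3$ with the $C^\infty$ topology. It is a Baire space, with charts given by normal graphs.

A **layer** along $\Sigma\in\mathcal T$ is a smooth solution of (1.1) on a closed one-sided or two-sided collar of $\Sigma$ with the following properties:

- the collar is smoothly foliated by nested tori, one of which is $\Sigma$;
- $B$ is nowhere zero and tangent to these tori;
- $p$ is constant on each of them.

The layer is **sheared** if the rotational transform $\iota$ has nonzero transverse derivative at $\Sigma$. A one-sided layer is **edge-stable** if the ideal-MHD energy $\delta W$ is coercive on displacements of sufficiently short angular wavelength supported sufficiently near $\Sigma$. The precise definition is (2.5).

**Theorem 1.** There is a residual set $\mathcal G\subset\mathcal T$ such that no $\Sigma\in\mathcal G$ carries

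(a) a sheared two-sided layer, or

(b) a sheared, edge-stable, one-sided layer.

Moreover, the tori that carry a layer of type (a) lie in a countable union of compact subsets of $\mathcal T$.

**Corollary 2.** Let $\Omega$ be a solid torus with $\partial\Omega\in\mathcal G$. No equilibrium in $C^\infty(\overline\Omega)$ forms a sheared layer along $\partial\Omega$ and satisfies one of the following:

1. $\operatorname{curl}B=0$ on $\partial\Omega$;
2. $\nabla p=0$ and $\nabla^2p=0$ on $\partial\Omega$, as for all force-free and vacuum fields;
3. $\nabla p=0$ on $\partial\Omega$, and $\iota$ is irrational there.

Nonzero edge shear is an open and dense condition on profiles. Thus the generic conjecture holds for edge-stable equilibria and for equilibria whose flux surfaces continue past the boundary. With no stability or continuation hypothesis, it holds in the class of profiles with $p'=0$ at the edge. No closeness to a symmetric configuration is assumed.

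I do not treat zero edge shear, or one-sided layers that neither continue nor are edge-stable. By [4, 7], "generic" cannot be replaced by "non-symmetric".

### Method

The obstruction is a resonance, as in the work of Seth, Varholm, Wahlén and Weber [11]. They average the streamwise component of the curl of the momentum equation along the closed streamlines of a shear flow. The resulting solvability condition obstructs three-dimensional water waves. Related conditions in plasma physics go back to Newcomb [12] and Grad.

Here the same component of the curl is the last equation in (3.3), and its solvability condition holds on every rational torus. Hardy's inequality at a high order $\sigma$ turns all these conditions into one estimate, with constant $O(1/\sigma)$ and no small divisors. This gives regularity in the angles, uniformly in the profiles, and proves (a). For (b), we put a small bump on the boundary and blow up. The limit is a Fuchsian system with no regular solution.

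The frequency splitting is a form of Bony's paralinearization. The large-$\sigma$ estimate resembles the radial point estimates of Melrose and Vasy. The Baire argument in §6 is the one behind Fort's theorem on semicontinuous maps.

## 2. Coordinates and linearization

### Boozer coordinates

We recall the construction from [13]. Write $F=i_B\mathrm{vol}=ds\wedge\alpha_s$, where $s$ labels the tori, and let $b=B^\flat$. The restrictions of $\alpha_s$ and $b$ to each torus are closed, because $dF=0$ and $i_Bdb=dp$. They are independent, because $\alpha_s\neq0$, $\alpha_s(B)=0$ and $b(B)>0$.

Integrating these forms identifies each torus with the quotient of $\mathbb R^2$ by their period lattice, smoothly in $s$. We obtain angles $\vartheta=(\theta,\phi)\in\mathbb T^2$ in which both restrictions have constant coefficients. By the shear assumption we may take $\iota=\iota_0+s$, with $\Sigma=\{s=0\}$. Reversing $\theta$ if necessary, a one-sided layer lies in $s\ge0$.

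Let $X(s,\vartheta)$ be the position map, and orient space by $X$. Put

$$D=\partial_\phi+(\iota_0+s)\partial_\theta,\qquad \alpha=d\theta-(\iota_0+s)d\phi,\qquad J=|\det dX|.$$

The frame $(\partial_s,\partial_\theta,D)$, indexed by $1,2,3$, is dual to $(ds,\alpha,d\phi)$. For a function $\Psi(s)\neq0$ we have $F=\Psi\,ds\wedge\alpha$ and $b=(\Psi/J)\,DX\cdot dX$. The equilibrium equations become

$$b(\partial_\theta)=b_2(s),\qquad b(D)=b_3(s),\qquad db(D,\partial_s)=p'(s)J/\Psi.\tag{2.1}$$

We write them as $\mathcal N(X)=0$ and call $\Psi,b_2,b_3,p$ the profiles. The operator $\mathcal N$ has no explicit dependence on $\vartheta$.

At a solution,

$$db=\Psi\,ds\wedge(a\alpha-e\,d\phi),\qquad e=p'J/\Psi^2,\qquad Da+\partial_\theta e=0.\tag{2.2}$$

The first identity defines $a$, and the last is $d(db)=0$.

### The linearized operator

Write a variation of $X$ as $dX(\xi)$, where $\xi=\Psi^{-1}(u\partial_s+\mu\partial_\theta)+\zeta D$. Put $\nu=b(\xi)$. Since $b(D)\ne0$, the triple $(u,\mu,\nu)$ determines $\xi$. For $U=(u,\mu)$ define

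$$Z(U)=(u,v),\qquad v=(Du,\ D\mu-u,\ -\partial_su-\partial_\theta\mu).$$

Since $[\partial_s,D]=\partial_\theta$,

$$Du=v_1,\quad D(\partial_su+v_3)=-\partial_\theta(u+v_2),\quad \partial_sv_1+\partial_\theta v_2+Dv_3=0.\tag{2.3}$$

Let $\Gamma$ be $J^{-1}$ times the Gram matrix of $(\partial_sX,\partial_\theta X,DX)$, and let $q=(p'/\Psi)\partial_s(J/\Psi)$. Define a symmetric matrix $M$, indexed by $0,\dots,3$, by

$$MZ\cdot Z=\Gamma v\cdot v+a(u^2+2uv_2)-2euv_3+qu^2 .$$

We have

$$L_\xi F=d(u\alpha-\mu\,ds)=-v_1\,\alpha\wedge d\phi+v_2\,ds\wedge d\phi-v_3\,ds\wedge\alpha.$$

The form $F$ is fixed, $b=*F$, and the metric varies by its Lie derivative. Hence

$$\delta b=L_\xi b-*L_\xi F=d\nu+\big((\Gamma v)_1-a\mu+\Psi e\zeta\big)ds+(MZ)_2\,\alpha+(MZ)_3\,d\phi,$$

$$(p'/\Psi)\,\delta J=e\,\partial_su+qu+\partial_\theta(e\mu)+\Psi D(e\zeta).$$

Any one-form $\Theta$ satisfies $d\Theta(D,\partial_s)=D\Theta_1-\partial_s\Theta_3+\Theta_2$. Using (2.2), the three components of $\mathcal N'(X)\,dX(\xi)$ are therefore

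$$(MZ)_2+\partial_\theta\nu,\qquad (MZ)_3+D\nu,\qquad D(MZ)_1-\partial_s(MZ)_3+(MZ)_2-(MZ)_0.\tag{2.4}$$

### Edge stability

The integral $\int MZ\cdot Z\,ds\,d\vartheta$ is the energy $2\delta W$ of [14] without the compression term, and $v/J$ is the perturbation of $B$. Write $f[k](s)$ for the angular Fourier coefficients of $f$, with $k=(m,n)$.

The layer is **edge-stable** if, for some $K$,

$$\int MZ(U)\cdot Z(U)\ge K^{-1}\int|Z(U)|^2\tag{2.5}$$

for all $U\in C_c^\infty((0,1/K)\times\mathbb T^2)$ with $U[k]=0$ for $|k|<K$. The inequality extends to complex $U$ in Hermitian form. By density, it extends to $U\in H^1$ with $u=0$ at both ends.

**Proposition 3.** Let $\gamma$ be the minimum over $\Sigma$ of the least eigenvalue of $\Gamma$. The layer is edge-stable if, for some constant $a_0$,

$$8\sup_\Sigma|a-a_0|+4\sup_\Sigma|e|+4\sup_\Sigma|q|<\gamma .$$

*Proof.* On a mode with $m\neq0$, $D$ acts as $im(s-s_k)$, where $s_k=-\iota_0-n/m$. So (2.3) gives $(s-s_k)(u'+v_3)=-(u+v_2)$ on that mode. Multiplying by $2\bar u$ and integrating,

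$$\int\big(|u|^2+2\operatorname{Re}\bar uv_2\big)=-2\operatorname{Re}\int(s-s_k)\bar uv_3 .$$

Here $|(s-s_k)u|=|v_1|/|m|$. Fix a small $c>0$. If $|m|\ge c|k|$, the right side is $O(\|v\|^2/|k|)$. If $|m|<c|k|$, then $|u|\lesssim|v_1|/|k|$, and the left side obeys the same bound.

Summing over modes gives $\int(u^2+2uv_2)=o(1)\|v\|^2$ as $K\to\infty$. It follows that $\|u\|\le(2+o(1))\|v\|$. Inserting both facts in the definition of $M$ proves (2.5). ∎

*Proof of Corollary 2 from Theorem 1.* In each case $e=q=0$ on $\Sigma$, so it suffices to show that $a$ is constant there. In case 1, $a=0$. In case 3, use $Da=0$ on $\Sigma$. In case 2, $e=O(s^2)$, and (2.2) gives $(m\iota_0+n+ms)\,a[k]=-m\,e[k]$. Thus $a[k](0)=0$ for $k\ne0$. ∎

## 3. Linearizing at one frequency

### Compact classes

For each integer $K$, fix a large integer $\sigma=\sigma(K)$. The two lower bounds required of it appear in Lemma 5 and just before (3.1). Put $\ell=200(\sigma+12)$.

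Let $I=[-1/K,1/K]$ or $I=[0,1/K]$. The class $\mathcal K=\mathcal K(K,K')$ consists of the solutions of (2.1) on $I\times\mathbb T^2$, together with their profiles and $\iota_0$, such that:

- $|\iota_0|$ and the $C^3$ norms of $X$ and the profiles are at most $K$;
- $J,|\Psi|\ge1/K$, and $X(0,\cdot)$ is $K$-bi-Lipschitz;
- the $W^{\ell,\infty}$ norms of $X$ and the profiles are at most $K'$;
- in the one-sided case, (2.5) holds.

Each class is compact in $C^{\ell-1}$. Every layer in Theorem 1 restricts to a member of one of these countably many classes.

Consider the following property on a subinterval $I'$:

$$\|X[k]\|_{C^{\sigma+10}(I')}\le C(1+|k|)^{-\rho}\quad\text{for all }k.\tag{$T_\rho$}$$

It holds uniformly on $\mathcal K$ for $\rho=\rho_0:=\ell-\sigma-10$. We assume it for some $\rho\ge\rho_0$, and fix $k$ with $N=|k|$ large.

Implicit constants and the threshold for $N$ may depend on $\mathcal K$, $\rho$, the constant in $(T_\rho)$ and other fixed data. They never depend on $k$ or on the member of the class. Constants written $C_*$ depend only on $\mathcal K$.

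### Coefficients and weights

A *coefficient* is one of the finitely many smooth functions of $\iota$ and of the 2-jets of $X$ and the profiles that occur below. Besides $M$, two are important. Since $\Gamma>0$, the map

$$Z\mapsto Y=(u,v_1,(MZ)_2,(MZ)_3)$$

is invertible. Write $Z=TY$, and define the matrix $\mathsf C$ by

$$\mathsf CY=-(u+v_2,\ 0,\ (MZ)_0,\ 0).$$

Its norm is bounded in terms of $K$. We require $\sigma\ge4(1+\sup|\mathsf C|)$.

Define

$$w(k+l)=(1+|l|/\Lambda)^{-4}(1+|l|/\sqrt N)^{-\rho/2},\qquad \|f\|_w^2=\sum_{k'}w(k')^2\|f[k']\|_{L^2(ds)}^2 .\tag{3.1}$$

We also regard $w$ as a Fourier multiplier. Let $c$ be a coefficient, or a derivative of one of order at most $\sigma+4$. By $(T_\rho)$ it has at least $\rho/2+10$ bounded angular derivatives. For each $s$, Young's inequality gives, on $L^2(\mathbb T^2)$,

$$\|wcw^{-1}-c\|\le\sum_l|c[l]|\Big((1+\tfrac{|l|}\Lambda)^4(1+\tfrac{|l|}{\sqrt N})^{\rho/2}-1\Big)\le \frac{C_*}\Lambda+O(N^{-1/2}).\tag{3.2}$$

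Fix $\Lambda$, depending only on $\mathcal K$, so that $C_*/\Lambda\le1/(4K)$ here.

Call $f$ **small** if $\|f\|_{H^{\sigma+4}}\lesssim N^{-0.98\rho}$. Call it **negligible** if its derivatives of order at most $\sigma+2$ are $O(N^{-1.2\rho})$ in $\|\cdot\|_w$. Multiplication by coefficients preserves both properties.

For fixed $c>0$, we have $w(k')\lesssim N^{-\rho/4}$ on $|k'-k|\ge cN$. So the part of a small function at those frequencies is negligible, as are its first derivatives.

### The high-frequency part of a solution

Split $X=X^\flat+X^\sharp$, where $X^\flat$ contains the modes $|k'|\le N^{0.99}$. From now on $u,\mu,\nu,Z$ are those of the variation $X^\sharp$. Define

$$R_1=(MZ)_1,\quad R_2=-\partial_\theta\nu,\quad R_3=-D\nu,\quad R_0=DR_1-\partial_sR_3+R_2 .$$

The following identities hold exactly:

$$DR_2=\partial_\theta R_3,\quad \partial_sR_3=DR_1+R_2-R_0,\quad D(\partial_sR_2-\partial_\theta R_1)=-\partial_\theta R_0.\tag{3.3}$$

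**Lemma 4.** The functions $u,\mu,\nu,Z,R$ are small, and $R-MZ$ is negligible.

*Proof.* By $(T_\rho)$,

$$\|X^\sharp\|_{C^{\sigma+10}}\lesssim N^{-0.99(\rho-\sigma-12)}\le N^{-0.98\rho}.$$

This gives the first claim. Taylor's formula gives

$$\mathcal N(X^\flat)=-\mathcal N'(X)X^\sharp+O(N^{-1.96\rho})\quad\text{in }C^{\sigma+8}.$$

Thus $\mathcal N(X^\flat)$ is small, and its modes with $|k'|\le N/2$ are negligible.

The profiles do not depend on $\vartheta$. By Bernstein's inequality and the chain rule, $j$ angular derivatives of $\mathcal N(X^\flat)$ are therefore $O_j(N^{0.99j})$ in $C^{\sigma+8}$, for every $j$. So the part with $|k'|>N/2$ is $O(N^{-\infty})$.

Hence $\mathcal N'(X)X^\sharp$ and its first derivatives are negligible. Now apply (2.4). ∎

## 4. Regularity in the angles

### The interior estimate

**Lemma 5.** On every compact subinterval of the interior of $I'$, we have $\|Z\|_w\lesssim N^{-1.2\rho}$.

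*Proof.* For $f$ on $\mathbb R\times\mathbb T^2$, let $\kappa$ be the variable dual to $s$. Put $\varrho=1+|\kappa|/N$ and $|||f|||=\|w\varrho^{\sigma-1}\hat f\|_{L^2}$.

*Hardy's inequality.* For a decaying function $f(\kappa)$, integrate $(\varrho^{2\sigma-1}\operatorname{sgn}\kappa)'|f|^2$ by parts. The point mass at $\kappa=0$ is positive, so

$$(\sigma-\tfrac12)\|\varrho^{\sigma-1}f\|\le N\|\varrho^\sigma f'\|.$$

Suppose that $Df=\partial_\theta g$, where $f$ and $g$ have compact support and $f[0]=0$. A mode of $f$ with $m'=0$ vanishes. For the other modes, $(s-s_{k'})f[k']=g[k']$. After translating $s_{k'}$ to $0$, the inequality above gives

$$|||f|||\le(\sigma-\tfrac12)^{-1}\big(N|||g|||+|||\partial_sg|||\big).\tag{4.1}$$

*Ellipticity.* Let $PZ$ be the list consisting of $\nabla u$, $\ \partial_sv_1+\partial_\theta v_2+Dv_3$, and

$$D(MZ)_2-\partial_\theta(MZ)_3,\quad D(MZ)_1-\partial_s(MZ)_3,\quad \partial_s(MZ)_2-\partial_\theta(MZ)_1 .$$

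The principal symbol of $P$ is injective. Indeed, a null vector at a covector $\eta\ne0$ has $u=0$, $\eta\cdot v=0$ and $\Gamma v\parallel\eta$, so $\Gamma v\cdot v=0$.

Let $\chi(s)$ be an interior cutoff. Extend the coefficients of $P$ by composing them with a smooth map $\mathbb R\to I'$ that is the identity near $\operatorname{supp}\chi$ and constant outside a compact set. Gårding's inequality gives $\|\nabla f\|\le C_0\|Pf\|+C\|f\|$, where $C_0$ depends only on $K$.

Conjugation by $w\varrho^{\sigma-1}$ changes the coefficients by operators of norm $O(1/\Lambda)+o(1)$, as in (3.2). We may enlarge $\Lambda$ within this proof, since that changes the norms only by bounded factors. Hence

$$|||\nabla(\chi Z)|||\le2C_0|||P(\chi Z)|||+C|||\chi Z|||.$$

*Absorption.* By (2.3), (3.3) and Lemma 4, all but three entries of $PZ$ are of order zero in $Z$, up to negligible terms. For those three, apply (4.1) to $\chi$ times the identities

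$$D(\partial_\theta u)=\partial_\theta v_1,\quad D(\partial_su+v_3)=-\partial_\theta(u+v_2),\quad D(\partial_sR_2-\partial_\theta R_1)=-\partial_\theta R_0 .$$

The zero modes are negligible. If $\tilde\chi$ is an interior cutoff equal to $1$ near $\operatorname{supp}\chi$, we obtain

$$|||\nabla(\chi Z)|||\le\frac{C_1}\sigma\big(N|||\chi Z|||+|||\nabla(\chi Z)|||\big)+C|||\tilde\chi Z|||+CN^{1-1.2\rho},$$

where $C_1$ depends only on $K$. The modes with $|k'|<N/2$ are negligible, so

$$N|||\chi Z|||\le2|||\nabla(\chi Z)|||+CN^{1-1.2\rho}.$$

We require $\sigma\ge6C_1$. Then

$$|||\chi Z|||\lesssim N^{-1}|||\tilde\chi Z|||+N^{-1.2\rho}.$$

Iterating with finitely many nested cutoffs proves the lemma. ∎

### The boundary estimate

**Lemma 6.** In the one-sided case, let $I'=[0,\delta_1]$ and $0<\delta<\delta_1$. Suppose that $U^0\in H^1$ vanishes for $s\ge\delta$, and that $u^0=u$ at $s=0$. Then, on $[0,\delta]$,

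$$\|Z\|_w\le C_*\|Z(U^0)\|_w+O(N^{-1.2\rho}).$$

*Proof.* Let $\chi(s)$ vanish near $0$ and equal $1$ near $\delta$. Let $V$ be the part of $U-U^0-\chi U$ with $|k'|\ge N/2$, and put $Z^1=Z(V)$. Since $Z(\chi U)=\chi Z-(0,0,0,\chi'u)$, Lemma 5 gives

$$\|Z-Z^1\|_w\le\|Z(U^0)\|_w+O(N^{-1.2\rho}).$$

The first component of $V$ vanishes at both ends. Integrating by parts and using (3.3), we get $\langle R,Z(w^2V)\rangle=0$. The map $U\mapsto Z(U)$ commutes with $w$. So (2.5) and (3.2) give

$$\tfrac1{2K}\|Z^1\|_w^2\le\operatorname{Re}\langle wMZ^1,wZ^1\rangle=\operatorname{Re}\langle w(MZ^1-R),wZ^1\rangle .$$

Finally, $MZ^1-R$ equals $M(Z^1-Z)$ plus a negligible term. ∎

To compute the boundary value, suppose that $\Phi(X(0,\cdot))=0$, where $\Phi$ lies in a bounded subset of $C^r(\mathbb R^3)$ and $|\nabla\Phi|\ge1/2$ on the surface. Assume $r\ge2\ell$ and $\rho\le0.9r$. Let $\tilde\Phi$ satisfy

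$$\|\tilde\Phi-\Phi\|_{C^3}\lesssim N^{-0.98r},\qquad \|\tilde\Phi\|_{C^j}\lesssim_jN^{0.99j}\quad\text{for all }j.\tag{4.2}$$

One choice is a smooth frequency truncation of $\Phi$ at $N^{0.99}$. On $s=0$, Taylor's formula gives

$$\nabla\Phi(X)\cdot X^\sharp=\tilde\Phi(X)-\tilde\Phi(X^\flat)+O(N^{-1.96\rho})\quad\text{in }C^1 .$$

In particular, $\tilde\Phi(X^\flat)=O(N^{-0.98\rho})$ in $C^1$. As in Lemma 4, its part with $|k'|>N/2$ is $O(N^{-\infty})$. Since $\nabla\Phi$ is normal to the surface, we conclude that

$$u|_{s=0}=\frac{\Psi}{\nabla\Phi(X)\cdot\partial_sX}\,\tilde\Phi(X)+E,\qquad \|E\|_w+\|\nabla_\vartheta E\|_w\lesssim N^{-1.2\rho}.\tag{4.3}$$

Here the norms are taken on $\mathbb T^2$. The prefactor has at least $\rho/2+10$ bounded derivatives, so it is a bounded multiplier for them.

### The bootstrap

**Proposition 7.** In a two-sided class, $(T_\rho)$ holds uniformly on $\frac12I$ for every $\rho$. In a one-sided class, $(T_{0.9r})$ holds on $\frac12I$, uniformly over the members with $\Phi$ as above.

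*Proof.* Assume $(T_\rho)$. We claim that $\|Z\|_w\lesssim N^{-\lambda}$ on a slightly smaller interval. In the two-sided case, Lemma 5 gives this with $\lambda=1.2\rho$. In the one-sided case, apply Lemma 6 with $U^0=(\chi(s)u|_{s=0},0)$ for a fixed cutoff $\chi$. By (4.2) and (4.3), it gives $\lambda=\min(1.2\rho,0.98r)$.

By Plancherel, $Z$ is bounded in $H^{\ell-3}$. Interpolation in $s$ gives $\|\partial_sZ\|_w\lesssim N^{-0.99\lambda}$. Also,

$$D\mu=u+v_2,\quad \partial_\theta\mu=-v_3-\partial_su,\quad \partial_\theta\nu=-R_2,\quad D\nu=-R_3.$$

Since zero modes are negligible, $\|X^\sharp\|_w\lesssim N^{-0.99\lambda}$. As $w(k)=1$, the same bound holds for $\|X[k]\|_{L^2}$. A second interpolation gives $\|X[k]\|_{C^{\sigma+10}}\lesssim N^{-0.98\lambda}$.

Thus $\rho$ improves to $1.1\rho$ in the two-sided case, and to $\min(1.1\rho,0.9r)$ in the one-sided case. Repeat finitely many times, on intervals containing $\frac12I$. ∎

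*Proof of Theorem 1(a).* In each two-sided class, the maps $X(0,\cdot)$ are uniformly bi-Lipschitz and bounded in every $C^j$. Their images lie in a compact subset of $\mathcal T$. Compact subsets are nowhere dense, because $\mathcal T$ is modelled on an infinite-dimensional Fréchet space. ∎

## 5. A boundary model with no regular solution

**Lemma 8.** Let $\mathcal H$ be a weighted $\ell^2$ space of $\mathbb C^4$-valued sequences, and let $y_l\in\mathbb R$. Suppose that $Y\in H^\sigma([y_-,y_+];\mathcal H)$ solves

$$(y-y_l)(Y'-\mathsf AY-F)[l]=(\mathsf CY+G)[l].$$

Assume that the operators $\mathsf A(y),\mathsf C(y)$ are bounded in $C^\sigma$, and that $\|\mathsf C(y)\|\le\sigma/4$. Then, for each compact interval $I_0\subset(y_-,y_+)$,

$$\|Y\|_{H^\sigma(I_0)}\le C\big(\|Y\|_{L^2}+\|F\|_{H^\sigma}+\|G\|_{H^\sigma}\big).$$

The constant does not depend on the weights or on the $y_l$. If no $y_l$ lies in $(y_--c,y_-)$, then $I_0$ may contain $y_-$, with $C$ depending also on $c$.

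*Proof.* Take a cutoff $0\le\eta\le1$ equal to $1$ on $I_0$ and vanishing near the excluded endpoints. Put

$$f=\eta^\sigma(Y'-\mathsf AY-F),\qquad g=\eta^\sigma(\mathsf CY+G).$$

Extend both by zero to $\mathbb R$, or to $[y_-,\infty)$ in the second case. If $y_l$ lies in this set, then $g[l](y_l)=0$ and

$$f[l]^{(\sigma-1)}(y)=\int_0^1t^{\sigma-1}g[l]^{(\sigma)}\big(y_l+t(y-y_l)\big)\,dt .$$

Minkowski's inequality gives $\|f[l]^{(\sigma-1)}\|\le(\sigma-\frac12)^{-1}\|g[l]^{(\sigma)}\|$. For the remaining $l$, direct division gives $\|f[l]^{(\sigma-1)}\|\le C\|g[l]\|_{H^{\sigma-1}}$. Summing over $l$ and using Leibniz' rule,

$$\|\eta^\sigma Y^{(\sigma)}\|\le\tfrac12\|\eta^\sigma Y^{(\sigma)}\|+C\sum_{j<\sigma}\|\eta^jY^{(j)}\|+C\|(F,G)\|_{H^\sigma}.$$

Conclude with the standard interpolation inequality $\|\eta^jY^{(j)}\|\le\varepsilon\|\eta^\sigma Y^{(\sigma)}\|+C_\varepsilon\|Y\|$ for $j<\sigma$. ∎

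### The model

Fix a member $X^0$ of a one-sided class. If its $\iota_0$ is rational, let $\tau=0$. Otherwise let $0<\tau\le1$. Put

$$x_l=\tau-(\iota_0l_1+l_2).$$

Let $\mathcal H$ have weight $(1+|l|/\Lambda)^{-4}$. The matrices $M,T,\mathsf C$ of $X^0$ at $s=0$ act on $\mathcal H$ by convolution.

A **model solution with data** $(h_l)$ is a function $Z=(u,v)\in L^2(\mathbb R_+;\mathcal H)$ such that, with $R=MZ$, each mode $l$ satisfies

$$\begin{gathered}v_1=i(x-x_l)u,\qquad v_1'=-iv_2,\qquad v_1(0)=-ix_lh_l,\\ (x-x_l)(R_2'-iR_1)=-R_0,\qquad R_3=0.\end{gathered}\tag{5.1}$$

Then $Y=(u,v_1,R_2,R_3)$ solves

$$(x-x_l)(Y'-\mathsf AY)[l]=(\mathsf CY)[l],\qquad \mathsf AY=(0,-iv_2,iR_1,0).\tag{5.2}$$

For $\tau>0$, call the solution **regular** if $Y\in H^\sigma([\tau/2,2\tau];\mathcal H)$. For $\tau=0$, call it regular if $Y\in H^\sigma([0,1];\mathcal H)$ and $u[0](0)=h_0$.

**Lemma 9.** Let $h_0=1$ and $h_l=0$ for $l\neq0$. There is no regular model solution with these data if $\iota_0$ is rational, or if $\iota_0$ is irrational and $\tau$ is sufficiently small.

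*Proof. Step 1: every model solution with these data satisfies $\|Z\|\le C\sqrt\tau$.*

Let $E_l$ be the space of $(u,v)\in L^2(\mathbb R_+)$ satisfying the first two equations of (5.1) and $v_1(0)=0$. For such an element, $v_1\in H_0^1(\mathbb R_+\setminus\{x_l\})$. By the ordinary Hardy inequality, the elements with $u,v_3\in C_c^\infty(0,\infty)$ are therefore dense in $E_l$. Integration by parts in (5.1) now shows that $R[l]\perp E_l$.

Next we show that $M$ is coercive on $\bigoplus E_l$, with constant $1/K$. Choose $k=(m,n)$ with $m\to\infty$ and $m\iota_0+n\to-\tau$. Given finitely many $u[l],v_3[l]\in C_c^\infty(0,\infty)$, apply (2.5) to

$$(u,v_3)=\sum_l(u[l],v_3[l])(ms)\,e^{i(k+l)\cdot\vartheta},\qquad \mu=-\partial_\theta^{-1}(v_3+\partial_su).$$

Change variables to $x=ms$. By (2.3), the modes of $v_1$ and $v_2$ converge to $i(x-x_l)u[l]$ and $-((x-x_l)u[l])'$. Coercivity follows in the limit.

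If $\tau=0$, put $Z^0=0$. Otherwise let $Z^0$ have only the mode $l=0$, with $u^0=\chi(x/\tau)$, $v_3^0=0$, and $v_1^0,v_2^0$ given by (5.1). Here $\chi$ is a cutoff with $\chi(0)=1$. In both cases $\|Z^0\|\le C\sqrt\tau$ and $(Z-Z^0)[l]\in E_l$ for all $l$. The weighted pairing at the end of Lemma 6 gives $\|Z-Z^0\|\le C\|Z^0\|$, which proves Step 1.

For $\tau=0$ we obtain $Z=0$, contradicting $u[0](0)=1$.

*Step 2: the irrational case.* Suppose that regular solutions exist for a sequence $\tau\to0$. In the variable $y=x/\tau$, the functions $Y$ are bounded in $L^2(\mathbb R_+;\mathcal H)$ by Step 1. They solve

$$(y-y_l)(Y'-\tau\mathsf AY)[l]=(\mathsf CY)[l],\qquad y_l=1-(\iota_0l_1+l_2)/\tau .$$

By Lemma 8 they are bounded in $H^\sigma$ near $y=1$. The equation for $l=0$ bounds $Y[0]$ in $H^1(0,\frac12)$, and (5.1) gives $u[0](0)=1$.

Pass to a weak limit, which retains this boundary value. For $l\neq0$ we have $|y_l|\to\infty$. So the limit $Y[l]$ is constant, and vanishes because it lies in $L^2(\mathbb R_+)$. The remaining mode satisfies

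$$(y-1)\,Y[0]'=\bar{\mathsf C}\,Y[0],$$

where $\bar{\mathsf C}$ is the mean of $\mathsf C$ over $\mathbb T^2$.

For $y\ne1$, the function $g=Y[0]^{(\sigma)}$ solves $(y-1)g'=(\bar{\mathsf C}-\sigma)g$. Since $|\bar{\mathsf C}|\le\sigma/4$, on each side of $1$ either $g=0$ or $|g|\gtrsim|y-1|^{-3\sigma/4}$ near $1$. The $H^\sigma$ bound excludes the second alternative.

Thus $Y[0]$ is a polynomial in $L^2(\mathbb R_+)$, hence zero. This contradicts $u[0](0)=1$. ∎

## 6. Proof of Theorem 1(b)

### Step 1: the residual set

In each one-sided class $\mathcal K$, choose countably many closed balls whose interiors form a base. Consider these balls and their intersections with the sets $\{\iota_0=c\}$, $c\in\mathbb Q$.

Each such set is compact. So the tori $X(0,\mathbb T^2)\in\mathcal T$ arising from it form a closed subset of $\mathcal T$, whose topological boundary is nowhere dense. Let $\mathcal G$ be the complement of all these boundaries and of the compact sets from part (a).

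Suppose that $\Sigma_0\in\mathcal G$ carries a layer $X^0\in\mathcal K$. By construction:

> (∗) Given a neighbourhood of $X^0$ in $\mathcal K$, every $\Sigma$ sufficiently close to $\Sigma_0$ equals $X(0,\mathbb T^2)$ for some $X$ in that neighbourhood. If $X^0$ has rational $\iota_0$, then $X$ can be chosen with the same $\iota_0$.

Fix $\tau$ as in Lemma 9. We shall construct the solution which that lemma forbids. From now on $C_*$ may also depend on $X^0$ and $\tau$.

### Step 2: a bump on the boundary

Fix $\vartheta_0\in\mathbb T^2$ and put $P_0=X^0(0,\vartheta_0)$. Let $\Phi_0\in C_c^\infty(\mathbb R^3)$ equal the signed distance to $\Sigma_0$ near $\Sigma_0$. Let $\beta\ge0$ be a smooth bump with $\beta(0)=1$ and small support. Let $\Sigma_L$ be the zero set, near $\Sigma_0$, of

$$\Phi=\Phi_0-L^{-r}\beta\big(L(\,\cdot-P_0)\big).$$

As $L\to\infty$, $\Phi$ stays bounded in $C^r$, and $\Sigma_L\to\Sigma_0$ in $C^{r-1}$.

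Let $j$ be a large integer. A $C^\infty$ neighbourhood constrains only finitely many derivatives. So by (∗) there is $r=r_j\ge2\ell$ such that, for all large $L$, the torus $\Sigma_L$ carries some $X\in\mathcal K$ within distance $1/j$ of $X^0$. By Proposition 7, these $X$ satisfy $(T_\rho)$ with $\rho=0.9r$, uniformly in $L$.

Choose $k=(m,n)$ with

$$L\le m\le2L,\qquad |m\iota_0+n+\tau|\le\varepsilon_j,$$

where $\iota_0$ is now that of $X$, and $\varepsilon_j\to0$. In the rational case we arrange $m\iota_0+n=0$. In the irrational case the choice is possible because the first $\lfloor\sqrt j\rfloor$ multiples of $\iota_0$ become dense modulo $1$ as $j\to\infty$. Note that $L\le N\le C_*L$.

The function $\tilde\Phi=\Phi_0$ satisfies (4.2). So (4.3) gives $u|_{s=0}=h+E$, where

$$h=\frac{\Psi}{\nabla\Phi(X)\cdot\partial_sX}\,L^{-r}\beta\big(L(X-P_0)\big).$$

The function $h$ has one sign, and $\int|h|\gtrsim N^{-r-2}$. If the support of $\beta$ is small enough in terms of $K$, the support of $h$ has diameter at most $1/N$. That support shrinks to $\vartheta_0$ as $j,L\to\infty$. Consequently,

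$$|h[k]|\gtrsim N^{-r-2},\qquad \Big|\frac{h[k+l]}{h[k]}\Big|\le2,\qquad \frac{h[k+l]}{h[k]}\to e^{-il\cdot\vartheta_0}.\tag{6.1}$$

### Step 3: bounds after rescaling

Replace each function $f$ by the sequence

$$\tilde f[l](x)=f[k+l](x/m)\,/\,h[k],\qquad |l|\le m/2,$$

measured with the weight $w(k+l)$. Negligible terms become $O(N^{-1.08r+r+3})$. For fixed $j$, this is $o(1)$ as $L\to\infty$.

Put $x_l=m\,s_{k+l}$, so that $|x_l|\le C_*(1+|l|)$. As $j,L\to\infty$, these numbers converge to the $x_l$ of §5.

Apply Lemma 6 with $\delta=1/(4K)$ and the following $U^0$.

- For $|l|\le m/2$, take $u^0[k+l]=u[k+l](0)\chi(ms)$, and choose $\mu^0$ so that $v_3^0=0$. By (2.3), the rescaled mode of $Z(U^0)$ has norm at most $C_*(1+|l|)\,|\tilde u[l](0)|$.
- For the other modes, use a fixed cutoff in $s$ and $\mu^0=0$. They contribute $O(N^{-1.2\rho})$ before rescaling.

By (6.1) and the first factor of the weight, for large $L$,

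$$\|\tilde Z\|_{L^2(0,m\delta)}\le C_* .\tag{6.2}$$

Write $\epsilon=1/m$, $c_l=1+l_1/m\in[\frac12,\frac32]$ and $t=x-x_l$. Dropping tildes, (2.3) and (3.3) read, on the mode $l$,

$$\begin{aligned}
t(u'+\epsilon v_3)&=-(u+v_2), & v_1'&=-ic_l(v_2+\epsilon tv_3), & v_1&=ic_ltu,\\
t(R_2'-ic_lR_1)&=-R_0, & R_3'&=\epsilon(ic_ltR_1+R_2-R_0), & R_3&=\epsilon tR_2 .
\end{aligned}\tag{6.3}$$

The factors $\epsilon t$ are uniformly bounded.

Put $Y=(u,v_1,R_2,R_3)$. By Lemma 4, $Z=TY+o(1)$ and $R=MTY+o(1)$ in $H^\sigma$. Truncating to $|l|\le m/2$ also costs only $o(1)$. So the four differential equations in (6.3) have the form required in Lemma 8, with $F,G=o(1)$. By (3.2), the operators are bounded by $C_*$ in $C^\sigma$, and $\|\mathsf C\|\le\sigma/4$.

In the irrational case, Lemma 8 and (6.2) give

$$\|Y\|_{H^\sigma(\tau/2,\,2\tau)}\le C_*.$$

In the rational case, $x_l=-(\iota_0l_1+l_2)/c_l$ is either zero or uniformly bounded away from zero. The last assertion of Lemma 8 then gives

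$$\|Y\|_{H^\sigma(0,1)}\le C_*.$$

These bounds do not depend on $j$, $r$ or $\vartheta_0$.

### Step 4: the limit

Choose $L=L_j\ge j$ so large that all the $o(1)$ errors above are at most $1/j$, and that $\rho/\sqrt N\le1/j$. The weights then converge pointwise to that of $\mathcal H$. Extract a subsequence along which each mode converges weakly on bounded intervals. The bounds of Step 3 persist by lower semicontinuity.

The relation $R=MZ+o(1)$ passes to the limit. Indeed, each Fourier coefficient of $M$ converges, locally uniformly in $x$, to that of $X^0$ at $s=0$. As in (3.2), the modes of $M$ with $|l|>l_*$ contribute an operator of norm at most $C_*/l_*+o(1)$.

Each $v_1[l]$ is bounded in $H^1(0,1)$ by (6.3), so its boundary value converges. In the rational case the same holds for $u[0]$.

Thus (6.3) converges to (5.1). By (6.1), we have obtained a regular model solution with data $h_l=e^{-il\cdot\vartheta_0}$, with bounds independent of $\vartheta_0$.

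The model is linear and does not depend on $\vartheta_0$. Average these solutions over finer and finer uniform grids of points $\vartheta_0$, and take a weak limit. The result is a regular model solution with $h_0=1$ and $h_l=0$ for $l\ne0$. This contradicts Lemma 9 and completes the proof of Theorem 1. ∎

## References

1. H. Grad, *Toroidal containment of a plasma*, Phys. Fluids 10 (1967), 137.
2. P. Constantin, T. D. Drivas, D. Ginsberg, *Flexibility and rigidity in steady fluid motion*, Comm. Math. Phys. 385 (2021).
3. J. Gómez-Serrano, L. Liehr, M. A. Taylor, *Counterexamples to Grad's conjecture*, arXiv:2609.24739.
4. M. Landreman, *Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces*, arXiv:2609.26742.
5. K. de Lacy, N. Sato, *An analytic toroidal MHD equilibrium with trivial Euclidean symmetry group*, arXiv:2611.16688.
6. A. Enciso, J. Peñafiel-Tomás, D. Peralta-Salas, *Counterexamples to Grad's conjecture of any knot type*, arXiv:2611.21574.
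7. W. Sengupta, A. Bhattacharjee, T. J. Klotz, A. O. Brown, *Exact force-free three-dimensional toroidal equilibria and the sawtooth q(0) problem*, arXiv:2611.31603.
8. J. W. Burby, I. Cho, M. Ruth, *Elasticized magnetohydrostatics*, arXiv:2610.36241.
9. A. Enciso, D. Peralta-Salas, *Obstructions to topological relaxation for generic magnetic fields*, arXiv:2308.15383.
10. A. Enciso, D. Peralta-Salas, *Beltrami fields with a nonconstant proportionality factor are rare*, Arch. Ration. Mech. Anal. 220 (2016), 243.
11. D. S. Seth, K. Varholm, E. Wahlén, J. Weber, *Rigidity of symmetric doubly-periodic water waves near shear flows*, arXiv preprint, April 2025.
12. W. A. Newcomb, *Magnetic differential equations*, Phys. Fluids 2 (1959), 362.
13. A. H. Boozer, *Plasma equilibrium with rational magnetic surfaces*, Phys. Fluids 24 (1981), 1999.
14. I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, *An energy principle for hydromagnetic stability problems*, Proc. Roy. Soc. A 244 (1958), 17.
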